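\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\R{{\mathbb R}}
\def\bx{{\mathbf x}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\ii{{\rm i}}
\def\oo{{\rm o}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Defocusing blow-up in three dimensions]{Blow-up for a defocusing nonlinear Schr\"odinger equation in three dimensions, with or without magnetic confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for some energy-supercritical power, the defocusing nonlinear Schr\"odinger equation on $\R^3$ has solutions that blow up in finite time from smooth, compactly supported data. This holds in every constant magnetic field, including the zero field. The singularity is self-similar and describes the collapse of an almost empty spherical cavity. The power is selected by a shooting argument and is not known to be an integer.
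\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We are concerned with the life span of solutions to the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_t\psi=\frac12\big(-i\nabla+A(\bx)\big)^2\psi+V(z)\psi+\lambda|\psi|^{2\sigma}\psi,\qquad\lambda>0 .
\end{equation}
Here $\bx=(x,z)\in\R^2\times\R$, and $A=\frac B2(-x_2,x_1,0)$ generates a constant field of strength $B\in\R$. The potential $V$ is real and smooth, and
\begin{equation}\label{Vhyp}
V^{(j)}\in L^\infty(\R)\quad\text{for all }j\ge2 .
\end{equation}
The choice $B=0$, $V=0$ gives the standard NLS on $\R^3$.

Frank, M\'ehats and Sparber \cite{FMS} studied \eqref{NLS} as $B\to\infty$ and derived an averaged model for it. They work in
\[
\Sigma^2=\{u\in H^2(\R^3):|\bx|^2u\in L^2(\R^3)\},
\]
and their results are local in time. As they point out for the averaged model, mass and energy do not control the life span in this space, even when $\lambda>0$. Kawakami \cite{Ka} obtained global results in the energy space under restrictions on $\sigma$. For \eqref{NLS} the threshold is the energy-critical power $\sigma=2$, at which solutions are global if $B=V=0$ \cite{CKSTT}. Whether smooth defocusing solutions can become singular above the energy-critical power is a well-known question, see Bourgain \cite{Bo}. We show that in three dimensions they can.

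Put $\alpha=\frac1{2\sigma}$. For $t<0$ and $\omega\in\R$, the function
\begin{equation}\label{Psi}
\Psi(t,\bx)=|t|^{-\alpha+i\omega}\,Q\big(\bx/\sqrt{|t|}\big)
\end{equation}
solves $i\partial_t\Psi=-\Delta\Psi+|\Psi|^{2\sigma}\Psi$ if and only if
\begin{equation}\label{Qeq}
\Delta Q+\frac i2\,y\cdot\nabla Q+(i\alpha+\omega)Q=|Q|^{2\sigma}Q,\qquad y\in\R^3 .
\end{equation}
A global radial solution of \eqref{Qeq} typically has a tail that oscillates like $e^{-i|y|^2/4}$, and then $\Psi(t)\notin\dot H^2$. The difficulty is to find a solution without this tail. Our main result is the following.

\begin{theorem}\label{thm}
There is a real number $\sigma\in(6+4\sqrt2,\,15)$ with the following properties.

\noindent{\rm(i)} For some $\omega<0$, equation \eqref{Qeq} has a smooth, radial, nowhere vanishing solution such that
\begin{equation}\label{symbol}
|\nabla^jQ(y)|\le C_j\langle y\rangle^{-\frac1\sigma-j}\quad\text{for all }j\ge0 .
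\end{equation}
{\rm(ii)} Let $B\in\R$, $\lambda>0$, $\delta>0$, and let $V$ satisfy \eqref{Vhyp}. There is $\psi_0\in C_c^\infty(\R^3)$ with $\|\psi_0\|_{H^1}+\|\psi_0\|_{L^{2\sigma+2}}<\delta$ such that the maximal solution $\psi\in C([0,T),\Sigma^2)$ of \eqref{NLS} with $\psi(0)=\psi_0$ has $T<\infty$. Moreover, with $\tau=(T-t)/2$,
\[
\sup_{y\in\R^3}\Big|(2\lambda\tau)^{\alpha}\,\tau^{-i\omega}\,\psi(t,\sqrt\tau\,y)-Q(y)\Big|\longrightarrow0\quad\text{as }t\to T .
\]
In particular, $\|\psi(t)\|_{L^\infty}\to\infty$ at the rate $(T-t)^{-1/(2\sigma)}$.
\end{theorem}

To our knowledge, no blow-up was known for a scalar defocusing NLS in three dimensions, for any power. Tao \cite{Ta} obtained it for systems with a specially designed nonlinearity. For the scalar equation, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved blow-up in certain dimensions $d\ge5$, starting from smooth imploding solutions of the compressible Euler equations. Non-radial solutions of this kind are constructed in \cite{CGSS}. A recent preprint of OpenAI \cite{OA} gives stable self-similar blow-up on the twelve-dimensional torus for a large odd power.

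As in \cite{MRRS}, we use the hydrodynamic form of the equation. Their implosions must shrink more slowly than $|t|^{1/2}$ for the quantum pressure to be negligible, and this is what requires $d\ge5$. We use a different flow, namely the collapse of an empty cavity. It goes back to Rayleigh \cite{Ra}, and was computed for compressible fluids by Hunter \cite{Hu} and Lazarus \cite{La}. In three dimensions the radius of Rayleigh's cavity is of order $|t|^{2/5}$, and the exponent increases with the compressibility, that is, as $\sigma$ decreases. We show that it equals $\frac12$ for some $\sigma$. The flow then has the scaling of the NLS, and \eqref{Qeq} becomes a singular perturbation of it as $\omega\to-\infty$. We solve this problem using $\sigma$ as a shooting parameter. No numerical computation is used.

\begin{remark}
The theorem falls short of the setting of \cite{FMS} in two respects. First, they take $\sigma\in\mathbb N$, whereas we obtain a power $\sigma$ for each sufficiently large $|\omega|$ and do not know whether any of these is an integer. Second, our data depend on $B$, and we say nothing about blow-up for the averaged model.
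\end{remark}

Section \ref{sec:wp} collects the Cauchy theory in scale-dependent norms. The collapsing cavity is constructed in Section \ref{sec:euler}. We prove assertion (i) in Section \ref{sec:match} and assertion (ii) in Section \ref{sec:dyn}.

\section{Well-posedness results}\label{sec:wp}

Throughout the paper $6+4\sqrt2<\sigma\le15$, so that $f(u)=|u|^{2\sigma}u$ is of class $C^4$ on $\mathbb C=\R^2$. Let $R_\theta$ be the rotation by $\theta$ about the $z$-axis. The function
\begin{equation}\label{frame}
\psi(t,\bx)=(2\lambda)^{-\alpha}\,u\big(\tfrac{t-T}2,R_{-Bt/2}\,\bx\big)
\end{equation}
solves \eqref{NLS} if and only if
\begin{equation}\label{ueq}
i\partial_tu=Hu+f(u),\qquad H=-\Delta+W,\qquad W=\tfrac{B^2}4|x|^2+2V(z).
\end{equation}
All derivatives of $W$ of order at least two are bounded. For such potentials $e^{-itH}$ is a strongly continuous group on $\Sigma^2$, see \cite{Fu,Ya}. Since $f$ is locally Lipschitz on $\Sigma^2$, equation \eqref{ueq} has a unique maximal solution for each datum in $\Sigma^2$.

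For $0<\tau\le1$ put $(D_\tau u)(y)=\tau^{\alpha-i\omega}u(\sqrt\tau\,y)$. If $u$ solves \eqref{ueq}, then $D_\tau u(\tau t)$ solves the same equation with $H$ replaced by
\[
H_\tau=-\Delta+W_\tau,\qquad W_\tau(y)=\tau W(\sqrt\tau\,y).
\]
We also allow $\tau=0$, with $H_0=-\Delta$. Set $\rho_\tau=\tau+\tau^2|y|^2$, so that $|W_\tau|\le C\rho_\tau$, and define
\[
[w]_\tau=\|\Delta w\|_{L^2}+\|\rho_\tau w\|_{L^2},\qquad\|w\|_\tau=\|w\|_{L^\infty}+[w]_\tau .
\]
For $\tau>0$ let $Y_\tau$ be $\Sigma^2$ with this norm, and let $Y_0=\{w\in C_0(\R^3):\nabla^2w\in L^2\}$. By cutting off and mollifying, $C_c^\infty$ is dense in $Y_0$. On $Y_0$ we define $e^{it\Delta}w=w+i\int_0^te^{is\Delta}\Delta w\,ds$.

\begin{lemma}\label{lem:norms}
Uniformly in $\tau\in[0,1]$, $|t|\le1$ and $\kappa\in(0,1]$,
\begin{gather*}
\|e^{-itH_\tau}w\|_\tau\le C\|w\|_\tau,\qquad\|D_\kappa w\|_{\kappa\tau}\le\kappa^\alpha\|w\|_\tau,\\
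\|gw\|_\tau\le C\big(\|g\|_{L^\infty}+\|\nabla^2g\|_{L^2}\big)\|w\|_\tau .
\end{gather*}
\end{lemma}

\begin{proof}
Rescaling the bound for $e^{-itH}$ on $\Sigma^2$ gives $[e^{-itH_\tau}w]_\tau\le C[w]_\tau$. Also $\|e^{-itH_\tau}w-w\|_{L^2}\le\|H_\tau w\|_{L^2}\le C[w]_\tau$. The first estimate now follows from $H^2\subset L^\infty$. The second follows from $\|D_\kappa w\|_{\kappa\tau}=\kappa^\alpha\|w\|_{L^\infty}+\kappa^{\alpha+1/4}[w]_\tau$, and the third from $\|\nabla w\|_{L^4}^2\le C\|w\|_{L^\infty}\|\nabla^2w\|_{L^2}$.
\end{proof}

\section{The hydrodynamic limit}\label{sec:euler}

Let $h>0$ and put
\[
\omega=-\frac1{4h},\qquad|y|=\frac{2r}{\sqrt h},\qquad Q(y)=|\omega|^\alpha e^{-ir^2/(2h)}P(r),\qquad K=3-\frac2\sigma .
\]
Then \eqref{Qeq} reads
\begin{equation}\label{Peq}
h^2\Big(P''+\frac2rP'\Big)+(r^2-1-ihK)P=|P|^{2\sigma}P .
\end{equation}
Where $P\ne0$ we write $P=ae^{i\theta}$ and use the notation
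\[
v=h\theta',\quad w=\frac{a'}a,\quad p=a^{2\sigma},\quad\zeta=\frac vr,\quad m=\sigma p-2v^2,\quad q(\zeta)=2\zeta^2-K\zeta+1 .
\]
Equation \eqref{Peq} is equivalent to
\begin{equation}\label{sys}
h^2\Big(w'+w^2+\frac{2w}r\Big)=G:=p+v^2+1-r^2,\qquad(r^2a^2v)'=Kr^2a^2 .
\end{equation}
The second equation implies
\begin{equation}\label{Gprime}
v'=K-2\zeta-2wv,\qquad G'=2mw-2rq(\zeta).
\end{equation}
The flow is subsonic where $m>0$ and supersonic where $m<0$. Since $K>2\sqrt2$, the polynomial $q$ has two real roots $\zeta_1<\zeta_2$. They lie in $[\frac35,\frac56]$, and are the endpoints of this interval when $\sigma=15$.

For $h=0$, \eqref{sys} is the self-similar Euler system. We fix the matching radius $r_0=\frac{11}{10}$.

\begin{proposition}\label{prop:euler}
There is an interval $I=[\sigma_1,\sigma_2]\subset(6+4\sqrt2,15)$ such that, for $\sigma\in I$, the system \eqref{sys} with $h=0$ has two solutions as follows. Both are smooth, positive and continuous in $\sigma$.

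\noindent{\rm(a)} The inner solution $(a_\ii,v_\ii)$ is defined on $(1,r_0]$ and has $m>0$ and $w>0$. It is the only solution on $(1,r_0)$ with $0<v\le K(r-1)$.

\noindent{\rm(b)} The outer solution $(a_\oo,v_\oo)$ is defined on $[r_0,\infty)$. For it, $m$ has exactly one zero $r_*>r_0$, and
\[
m'(r_*)<0,\qquad(r^2a^2p/v)'(r_*)<0 .
\]
The functions $rw+\frac1\sigma$ and $\zeta-1$, and all their $r\partial_r$-derivatives, are $O(r^{-2})$ uniformly in $\sigma\in I$.

\noindent{\rm(c)} The difference $v_\ii(r_0)-v_\oo(r_0)$ is negative at $\sigma_1$ and positive at $\sigma_2$.
\end{proposition}

\begin{proof}
For $h=0$ we have $G=0$. With $M=m/r^2$, this and \eqref{Gprime} give
\begin{equation}\label{Mrel}
M=\sigma(1-r^{-2})-(\sigma+2)\zeta^2,\qquad rw=q/M .
\end{equation}
Denoting $r\partial_r$ by a dot, we obtain the autonomous system
\begin{equation}\label{plane}
\dot\zeta=K-3\zeta-\frac{2\zeta q}M,\qquad\dot M=-4-2M+2(\sigma+2)(M+2\zeta^2)\frac qM .
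\end{equation}
Conversely, a solution of \eqref{plane} determines $r$ by \eqref{Mrel} and $p$ by $\sigma p=r^2(M+2\zeta^2)$. Let $\mathcal V$ be the polynomial vector field obtained by multiplying \eqref{plane} by $M$. It vanishes at $(0,0)$, $(\zeta_1,0)$ and $(\zeta_2,0)$.

\emph{Step 1: the inner solution.} The origin corresponds to $r=1$ and is a saddle of $\mathcal V$, with eigenvalues $2\sigma$ and $-2$. Let $(a_\ii,v_\ii)$ be given by the branch of its unstable manifold in $\{M>0\}$. Along this branch $\dot\zeta\to K\sigma/(\sigma+1)$ as $r\downarrow1$.

If $1<r\le r_0$, $0<v\le K(r-1)$ and $G=0$, then
\begin{equation}\label{near1}
p\ge\tfrac{11}{10}(r-1),\qquad m\ge10(r-1),\qquad\zeta<\zeta_1 .
\end{equation}
Hence $w>0$ and $v'<K$, while $v'=K$ at $v=0$. So the branch satisfies $0<v\le K(r-1)$ up to $r_0$. Any solution with this bound tends to the origin as $r\downarrow1$, and thus lies on the branch. This proves (a).

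\emph{Step 2: the sonic point.} At $(\zeta,0)$ with $\zeta\in\{\zeta_1,\zeta_2\}$, the linearization of $\mathcal V$ is
\[
\begin{pmatrix}2-4\zeta^2&\zeta^{-1}-\zeta\\4(\sigma+2)\zeta^2q'(\zeta)&-4\end{pmatrix}.
\]
Its trace is $-2-4\zeta^2$, and its determinant is $-4\zeta q'(\zeta)(\sigma-(\sigma+2)\zeta^2)$. The last factor is positive, so $(\zeta_1,0)$ is a sink and $(\zeta_2,0)$ is a saddle. The negative eigenvalue $\Lambda$ of the saddle is smaller than the trace,
\begin{equation}\label{Lambda}
\Lambda<-2-4\zeta_2^2 .
\end{equation}
The stable manifold of the saddle is an analytic graph over $M$, on which $\zeta$ decreases with $M$. On this graph \eqref{plane} is regular, and $\dot M=\Lambda$ at $M=0$. It therefore gives a smooth solution $(a_\oo,v_\oo)$ near the radius $r_*$ defined by $\sigma r_*^{-2}=\sigma-(\sigma+2)\zeta_2^2$, and $m'(r_*)<0$.

At $r_*$, \eqref{plane} gives $\Lambda=-4+4(\sigma+2)\zeta_2^2\,rw$. Using \eqref{Gprime} and \eqref{Lambda}, we find at this point
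\[
r\partial_r\log(r^2a^2p/v)=2-\zeta_2^{-2}+2(\sigma+2)rw=\frac{\Lambda+2+4\zeta_2^2}{2\zeta_2^2}<0 .
\]

\emph{Step 3: large $r$.} For $r>r_*$ the solution enters the region $\{\zeta>\zeta_2,\ M<0,\ p>0\}$. There $\zeta<1$ and $M>-2$, so $\dot M<0$. Also $\dot\zeta>0$ when $\zeta=\zeta_2$, and $\dot p=2\sigma pq/M<0$. The solution thus stays in the region for all $r>r_*$, and $p$ is bounded. From $\zeta^2=1-(1+p)r^{-2}$ we get $(\zeta,M)=(1,-2)+O(r^{-2})$. The limit is an equilibrium of \eqref{plane}, at which $q/M=-1/\sigma$. This gives the bounds in (b).

\emph{Step 4: decreasing $r$.} In the strip $\{\zeta_1\le\zeta\le\zeta_2,\ M>0\}$ we have $\dot\zeta\ge K-3\zeta_2>0$ and $\dot M\le-4$. Followed backwards, the outer solution therefore crosses $\zeta=\zeta_1$ transversally at some radius $R<r_*$, with $M>0$. It then enters
\[
\mathcal T=\{0<\zeta<\zeta_1,\ M>0\}.
\]
It cannot return to $\zeta=\zeta_1$, where $\dot\zeta>0$, and it cannot tend to the sink. Since $r$ is monotone, one of three things happens:
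\begin{itemize}
\item it leaves $\mathcal T$ through $\{M=0,\ 0<\zeta<\zeta_1\}$, and we write $\sigma\in S_-$;
\item it leaves $\mathcal T$ through $\{\zeta=0,\ M>0\}$, and we write $\sigma\in S_+$;
\item it tends to the origin, and so coincides with the inner solution.
\end{itemize}
The field $\mathcal V$ is transversal to both exits, so $S_-$ and $S_+$ are open. To see that they are not empty, we use
\[
\Gamma=r^3(K-3\zeta),\qquad\dot\Gamma=6r^3\zeta q/M .
\]

As $\sigma\downarrow6+4\sqrt2$, we have $K\to2\sqrt2$, $\zeta_1\to1/\sqrt2$ and $r_*^2\to1+\sqrt2$. Since $(1+\sqrt2)^3<16$, it follows that $\Gamma(R)\le r_*^3(K-3\zeta_1)<K$ for $\sigma$ close to $6+4\sqrt2$. In $\mathcal T$, $\Gamma$ decreases as $r$ decreases, while $\Gamma\ge K$ when $\zeta=0$ and $r\ge1$. So these $\sigma$ belong to $S_-$.

Now let $\sigma=15$, so that $K=\frac{43}{15}$ and $r_*^2=\frac{108}{23}$. Since $\Gamma(R)\ge\Gamma(r_*)$, we have $R^3\ge\frac{11}{32}r_*^3>\frac{35}{11}$. Thus at $r=R$ the solution lies strictly below the curve $\zeta=\frac78(1-r^{-3})$. On the part of this curve with $0<\zeta<\frac35$, the inequality $1-r^{-2}\ge\frac23(1-r^{-3})$ gives
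\[
M\ge\zeta\big(\tfrac{80}7-17\zeta\big)>17\zeta\big(\tfrac35-\zeta\big),\qquad\frac{2\zeta q}M<\frac4{17}\cdot\frac56<K-\frac{21}8 .
\]
So solutions cross this part of the curve upwards as $r$ increases. The outer solution therefore stays below the curve for $r<R$, and cannot reach $M=0$ with $\zeta>0$. It is not the inner solution, whose initial slope $\frac{43}{16}$ exceeds $\frac{21}8$. Hence $15\in S_+$.

Finally, let $\sigma^-=\sup S_-$ and $\sigma^+=\inf(S_+\cap[\sigma^-,15])$. For $\sigma\in[\sigma^-,\sigma^+]$ the two solutions coincide. By continuity, for $\sigma$ near this interval the outer solution extends to $r_0$, with $\zeta>0$ and $M>0$ on $[r_0,r_*)$. Choose $\sigma_1\in S_-$ slightly below $\sigma^-$ and $\sigma_2\in S_+$ slightly above $\sigma^+$. Distinct solutions $\zeta(r)$ do not cross in $\{M>0\}$, and (c) follows.
\end{proof}

\section{A-priori estimates and matching}\label{sec:match}

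In this section $\sigma\in I$ and $h$ is small. Constants do not depend on $\sigma$ or $h$, except in Lemma \ref{lem:symbol}. Where $m>0$ we define
\begin{equation}\label{xi}
\xi=w-\frac{rq(\zeta)}m,\qquad\text{so that}\qquad G'=2m\xi .
\end{equation}
We construct a family of solutions of \eqref{sys} on each side of $r_0$, and then match the values of $\xi$, $G$ and $v$ at $r_0$.

\subsection{The outer family}
Put $b=ra_\oo$ and
\[
J=b^2v_\oo,\qquad\beta=\frac{b^2a_\oo^{2\sigma}}{v_\oo},\qquad\varrho=\frac{b\,\partial_r^2b}{v_\oo},\qquad s=1+\int_{r_0}^rv_\oo\,dr .
\]
Up to Lemma \ref{lem:symbol}, primes denote derivatives in $s\in[1,\infty)$. We look for solutions of the form $a=a_\oo e^\phi$, $v=v_\oo+N/b^2$, and write $X=J\phi'$. Then \eqref{sys} becomes
\begin{equation}\label{outer}
\begin{aligned}
h^2X'&=\beta(e^{2\sigma\phi}-1)+2N+(N^2-h^2X^2)/J-h^2\varrho,\\
N'&=-2X-2NX/J .
\end{aligned}
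\end{equation}
We solve the second equation by
\[
N=2e^{-2\phi}\int_s^\infty Xe^{2\phi}.
\]
Differentiating the first equation gives
\begin{equation}\label{lin}
h^2X''+\mu X-\gamma\phi=F,\qquad X=J\phi',
\end{equation}
where $\mu=4-2\sigma\beta/J$, $\gamma=2\sigma\beta'$, and $F$ stands for
\begin{equation}\label{Fdef}
\begin{aligned}
F(\phi)={}&\beta'(e^{2\sigma\phi}-1-2\sigma\phi)+\frac{2\sigma\beta}J(e^{2\sigma\phi}-1)X\\
&-\frac{4NX}J+\Big(\frac{N^2-h^2X^2}J\Big)'-h^2\varrho' .
\end{aligned}
\end{equation}

Let $\nu=\frac12+\frac1\sigma$. By Proposition \ref{prop:euler}(b), $J$ is comparable to $s^{2-\nu}$, and $\beta,\varrho=O(s^{-\nu})$. Each derivative of these functions gains a factor $s^{-1}$. Moreover $\mu=-2m/v_\oo^2$, with $m$ evaluated on the outer solution. So $\mu$ has a single zero $s_*$, and
\begin{equation}\label{signs}
\mu'(s_*)>0,\qquad\gamma(s_*)<0 .
\end{equation}
We use the norms
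\begin{align*}
\|\phi\|_h&=\|\phi\|_{L^\infty}+\|sX\|_{L^2}+h\|sX'\|_{L^2}+h^2\|sX''\|_{L^2},\\
\|F\|_*&=\|sF\|_{L^2}+\|s^2F'\|_{L^2}.
\end{align*}
By the one-dimensional Sobolev inequality and the Schwarz inequality, for $\|\phi\|_h\le1$,
\begin{equation}\label{ptw}
h^{1/2}s|X|+h^{3/2}s|X'|+s^{1/2}|N|\le C\|\phi\|_h .
\end{equation}

\begin{lemma}\label{lem:lin}
For $\|F\|_*<\infty$ and $\ell\in\R$, equation \eqref{lin} has a unique solution with $X(1)=\ell$ and $\|\phi\|_h<\infty$. It satisfies
\begin{equation}\label{linest}
\|\phi\|_h\le C\big(\|F\|_*+h^{1/2}|\ell|\big).
\end{equation}
\end{lemma}

\begin{proof}
We prove \eqref{linest} on $[1,\infty)$, and also, uniformly in $L\ge2s_*$, on $[1,L]$ under the conditions $X(L)=X'(L)=0$. On $[1,L]$ we have three linear conditions for a third-order equation, so the estimate implies solvability. Letting $L\to\infty$ then gives existence on $[1,\infty)$.

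Put $\mathsf n=\|\phi\|_h$ and $\mathsf d=\|F\|_*+h^{1/2}|\ell|+\|\phi\|_{L^\infty}$. For any smooth weight $\Theta$,
\begin{multline*}
\Big[\Theta\Big(\frac{h^2}2X'^2+\frac\mu2X^2-(F+\gamma\phi)X\Big)\Big]'\\
=\frac{\Theta'}2h^2X'^2+\Big(\frac{(\Theta\mu)'}2-\frac{\Theta\gamma}J\Big)X^2-\big((\Theta F)'+(\Theta\gamma)'\phi\big)X .
\end{multline*}
We can choose a small $\delta>0$ and a nondecreasing $\Theta$, vanishing near $s=1$ and proportional to $s^3$ at infinity, such that
\[
\Theta'\ge cs^2,\qquad\frac{(\Theta\mu)'}2-\frac{\Theta\gamma}J\ge cs^2\qquad\text{for }s\ge s_*-\delta .
\]
Indeed, by \eqref{signs} we may take $\Theta'=\Theta$ on $[s_*-\delta,s_*]$. Beyond $s_*$ we have $\mu>0$, and we take $\Theta'/\Theta$ large on a compact interval. At infinity $\mu\to4$ and $|\mu'|+|\gamma/J|=O(s^{-3})$, so $\Theta'/\Theta\ge3/s$ suffices.

We integrate the identity. On $[1,L]$ the boundary terms vanish. On $[1,\infty)$ the bracket is $s$ times an integrable function, so it tends to zero along a sequence. Since $\nu>\frac12$, we obtain
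\[
\int_{s\ge s_*-\delta}s^2(h^2X'^2+X^2)\le C\int_1^{s_*-\delta}X^2+C\mathsf d\,\mathsf n .
\]
Next we multiply \eqref{lin} by $X$ times a cut-off that equals one on $[1,s_*-\delta]$ and is supported where $\mu<0$. By \eqref{ptw}, the boundary term $h^2|\ell X'(1)|$ is at most $Ch^{1/2}|\ell|\,\mathsf n$. Hence
\[
\int_1^{s_*-\delta}(h^2X'^2+X^2)\le C\mathsf d\,\mathsf n+Ch\,\mathsf n^2 .
\]
The equation also gives $h^2\|sX''\|_{L^2}\le C(\|sX\|_{L^2}+\mathsf d)$. Together these bounds yield $\mathsf n\le C\mathsf d$.

It remains to remove $\|\phi\|_{L^\infty}$ from $\mathsf d$. If this were impossible, there would be a sequence with $h\to0$, $\mathsf n=1$ and $\|F\|_*+h^{1/2}|\ell|\to0$. We extend $\phi$ by a constant beyond $L$. Since $\phi'=X/J$ with $sX$ bounded in $L^2$, a subsequence converges uniformly, and $\sigma$ and $L$ may be assumed to converge as well. The limit $\phi_0$ is bounded, is nonzero because $\mathsf n\le C\mathsf d$, and solves
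\[
\mu J\phi_0'=\gamma\phi_0
\]
on the limiting interval. On either side of $s_*$, a nonzero solution of this equation behaves like $|s-s_*|^e$, where $e=(\gamma/\mu'J)(s_*)$. By \eqref{signs}, $e<0$. So $\phi_0=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:outer}
For $|\eta|\le h^{3/4}$, the system \eqref{sys} has a solution on $[r_0,\infty)$ with $\xi(r_0)=\eta$ and $\|\phi\|_h\le Ch^{5/4}$. Its values $(a,w,v)$ at $r_0$ are continuous in $(\sigma,\eta)$. Uniformly on compact intervals, $(a,w,v)-(a_\oo,w_\oo,v_\oo)\to0$ as $h\to0$.
\end{proposition}

\begin{proof}
We have $\|F(0)\|_*\le Ch^2$. For $\|\phi\|_h,\|\tilde\phi\|_h\le\delta\le h$, we claim that
\begin{equation}\label{Flip}
\|F(\phi)-F(\tilde\phi)\|_*\le Ch^{-1}\delta\,\|\phi-\tilde\phi\|_h .
\end{equation}
To see this, differentiate \eqref{Fdef}, eliminate $N'$ by \eqref{outer}, and use \eqref{ptw}. The largest terms in $F'$ are of the form $s^{-2}\phi X'$ and $NX'/J$, and they lose a factor $h^{-1}$. The terms $X^2/J$, $h^2X'^2/J$ and $h^2XX''/J$ lose $h^{-1/2}$, and the remaining ones lose no more. The decay is sufficient because $\frac12<\nu<1$.

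Since $w=w_\oo+X/b^2$ and $\xi$ vanishes on the outer solution, the condition $\xi(r_0)=\eta$ has the form
\[
X(1)=b(r_0)^2\eta+\ell\big(\phi(1),N(1)\big),
\]
where $\ell$ is smooth and $\ell(0,0)=0$. By Lemma \ref{lem:lin} and \eqref{Flip}, the problem is a fixed point equation for a contraction on a ball $\|\phi\|_h\le Ch^{5/4}$, with Lipschitz constant $O(h^{1/4})$. For the fixed point, the two sides of the first equation in \eqref{outer} have the same derivative and tend to zero at infinity. So they are equal.

The convergence follows from \eqref{ptw}. For fixed $h$ the ball is compact under local $C^1$ convergence of $(\phi,X)$, so continuity in $(\sigma,\eta)$ follows from uniqueness.
\end{proof}

\begin{lemma}\label{lem:symbol}
For each solution in Proposition \ref{prop:outer}, the corresponding function $Q$ satisfies \eqref{symbol} for large $|y|$.
\end{lemma}

\begin{proof}
Here $h$ is fixed. We use the variable $\rho=|y|^2/4=r^2/h$, which is comparable to $s$. Then $|Q|$ is comparable to $\rho^{-\alpha}$, and
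\[
u:=\frac{\partial_\rho Q}Q=\frac{hw_\oo+i(v_\oo-r)}{2r}+\frac{hX+iN}{2rb^2}.
\]
Let $u_j=\partial_\rho^ju$. It suffices to show that $u_j=O(\rho^{-1-j})$ for all $j$. For $j=0,1$ this follows from Proposition \ref{prop:euler}(b), \eqref{outer} and \eqref{ptw}.

Equation \eqref{Qeq} reads
\[
u_1+u^2+\Big(i+\frac3{2\rho}\Big)u=\frac{|Q|^{2\sigma}-\omega-i\alpha}\rho .
\]
Put $E=e^{i\rho}\rho^{3/2}Q^2$. Then $|E|$ is comparable to $\rho^{K/2}$ and $\partial_\rho E/E=i+O(\rho^{-1})$. Differentiating the equation $j\ge1$ times gives $\partial_\rho(Eu_j)=Ef_j$, where $f_j$ involves only $\rho^{-1}$, $|Q|^{2\sigma}$ and $u_0,\dots,u_{j-1}$.

Suppose that $j\ge2$ and that the claim holds below $j$. The equation for $u_{j-1}$ gives $u_j=O(\rho^{-j})$. We have $f_j=O(\rho^{-1-j})$. Also $\partial_\rho f_j=O(\rho^{-2-j})$, because $u_j$ occurs in it with a coefficient $O(\rho^{-2})$. Hence
\[
\partial_\rho\big(E(u_j+if_j)\big)=O(\rho^{K/2-2-j}).
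\]
Since $j>K/2$, the function $E(u_j+if_j)$ tends to zero. Integration from infinity gives $u_j=O(\rho^{-1-j})$.
\end{proof}

\subsection{The inner family}
Primes again denote $r$-derivatives. For $c>0$, let $P$ be the solution of \eqref{Peq} that is regular at the origin and has $P(0)=c$. It depends continuously on $(\sigma,c)$, and exists as long as it is bounded. We have
\begin{equation}\label{flux}
r^2a^2v=hr^2\operatorname{Im}(\bar PP')=K\int_0^rt^2a(t)^2\,dt,
\end{equation}
so $P$ does not vanish. Since $G>0$ on $[0,1]$, we have $w>0$ on $(0,1]$.

Suppose that $w=w'=0$ at some $r\in(0,r_0]$. Then $G=0$, so $\zeta^2<1-r_0^{-2}<\zeta_1^2$. By \eqref{Gprime}, $h^2w''=-2rq(\zeta)<0$. Consequently,
\begin{equation}\label{notouch}
\text{if $w\ge0$ on $[0,r_1)$ with $r_1\le r_0$, then $w>0$ on $(0,r_1)$.}
\end{equation}
Put $w_*=1+\max_Iw_\ii(r_0)$.

\begin{lemma}\label{lem:inner}
Suppose that $P$ exists on $[0,r_0]$ and that $w\ge0$ there. Then $p(r_0)\ge\frac1{100}$. If also $w(r_0)\le w_*$, then on $[1.09,r_0]$ we have $m\ge\frac12$ and $w\le C$, and $(a,v)-(a_\ii,v_\ii)\to0$ as $h\to0$, uniformly over all such solutions.
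\end{lemma}

\begin{proof}
It is enough to consider a sequence of such solutions with $h\to0$ and $\sigma$ convergent, and we may pass to subsequences. The first equation in \eqref{sys} shows that if $r\ge\frac12$ and $G\ge\delta>0$ on $[r-h,r]$, then $w(r)\ge c_\delta/h$.

For small $\delta>0$ this applies on $[1-2\delta,1-\delta]$, so
\begin{equation}\label{expo}
a(1-2\delta)/a(1-\delta)\to0 .
\end{equation}
Since $a$ is nondecreasing, \eqref{flux} gives
\begin{equation}\label{vbound}
v\le K(r-1)+o(1),\qquad G\le p-\tfrac{11}{10}(r-1)+o(1)\qquad\text{on }[1,r_0].
\end{equation}
The positive function $ra$ solves $h^2(ra)''=G\,ra$. By Sturm comparison, $G$ cannot stay below a negative constant on a fixed interval. As $p$ is nondecreasing, \eqref{vbound} implies $\liminf p(r)\ge\frac{11}{10}(r-1)$ for $1<r\le r_0$. This proves the first assertion, and shows that $m\ge\frac12$ on $[1.08,r_0]$.

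Now assume $w(r_0)\le w_*$. Then $p\le2$ on $[0,r_0-h]$, since otherwise $G\ge1$ on $[r_0-h,r_0]$ and $w(r_0)$ would be of order $1/h$. By Helly's theorem, $a$ converges pointwise on $[0,r_0)$ to a monotone function $a_0$. It vanishes on $[0,1)$ by \eqref{expo}, and it is positive on $(1,r_0)$. There $v$ converges to the function $v_0$ given by \eqref{flux}, and $0<v_0\le K(r-1)$.

Passing to the limit in $h^2(ra)''=G\,ra$ in the sense of distributions, we find $G=0$ almost everywhere for $(a_0,v_0)$. By \eqref{near1}, $m>0$ at these points. When the continuous quantity $r^2a^2v$ is held fixed, $m$ increases with $a$ and $a\,\partial_aG=2m$. So $G=0$ has at most one root $a$ with $m>0$. It follows that $a_0$ has no jumps, and by the implicit function theorem it is smooth. Proposition \ref{prop:euler}(a) now gives $(a_0,v_0)=(a_\ii,v_\ii)$. The convergence is locally uniform in $(1,r_0)$, because $a$ is monotone.

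It remains to reach the endpoint. By \eqref{sys} and \eqref{Gprime},
\[
h^2\Big(w''+2\Big(w+\frac1r\Big)w'-\frac{2w}{r^2}\Big)=2mw-2rq(\zeta).
\]
At an interior maximum of $w$ in $[1.08,r_0]$ this gives $w\le rq/m\le C$. By the mean value theorem, $w\le C$ at some point of $[1.08,1.09]$. As $w(r_0)\le w_*$, we conclude that $w\le C$ on $[1.09,r_0]$. So $a$ and $v$ are equicontinuous there, and the convergence is uniform up to $r_0$.
\end{proof}

\subsection{Matching}

\begin{lemma}\label{lem:sign}
Let $\delta,C_1>0$ be fixed and $h$ small. Consider a solution of \eqref{sys} with $a,|v|,|w|\le C_1$, $m\ge1/C_1$ and $|\xi(r_0)|=h^{3/4}$. If it is given on $[r_0-\delta,r_0]$, then $G(r_0)\xi(r_0)>0$. If it is given on $[r_0,r_0+\delta]$, then $G(r_0)\xi(r_0)<0$.
\end{lemma}

\begin{proof}
The function $rq/m$ has a bounded derivative. So \eqref{sys} and \eqref{xi} give
\[
\xi'=h^{-2}G+O(1),\qquad G'=2m\xi .
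\]
By the symmetries of this system, it suffices to exclude $\xi(r_0)=h^{3/4}$ and $G(r_0)\ge0$ on the right interval. In that case, as long as $\xi\ge\frac12h^{3/4}$, we have $G\ge h^{3/4}(r-r_0)/C_1$ and
\[
\xi\ge h^{3/4}-C(r-r_0)+\frac{h^{-5/4}}{2C_1}(r-r_0)^2\ge h^{3/4}-Ch^{5/4}.
\]
So these bounds hold up to $r_0+\delta$. This contradicts the boundedness of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}{\rm(i)}]
Fix a small $h$. Choose $c_1>0$ so small that, for $c=c_1$ and all $\sigma\in I$, the regular solution exists on $[0,r_0]$ with $p<\frac1{100}$. We divide the rectangle $I\times[c_1,2]$ of parameters $(\sigma,c)$ into three sets:
\begin{itemize}
\item $\mathcal D$, where $w<0$ somewhere in $(0,r_0]$;
\item $\mathcal M$, where the solution exists on $[0,r_0]$, $w\ge0$ there, and $w(r_0)\le w_*$;
\item $\mathcal U$, the rest.
\end{itemize}
The set $\mathcal D$ is open, and it contains the edge $c=c_1$ by Lemma \ref{lem:inner}. If $p>2$ and $w\ge0$ at some point of $[0,r_0]$, then $G$ and $w$ stay positive afterwards. On $\mathcal M$ we have $p<1$, by Lemma \ref{lem:inner}. These facts and \eqref{notouch} show that $\mathcal U$ is open and contains the edge $c=2$.

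On the closed set $\mathcal M$, the number $\eta=\xi(r_0)$ is continuous. By \eqref{notouch}, a point of $\mathcal M\cap\overline{\mathcal D}$ has $w(r_0)=0$, and a point of $\mathcal M\cap\overline{\mathcal U}$ has $w(r_0)=w_*$. By Lemma \ref{lem:inner}, $\eta=w(r_0)-w_\ii(r_0)+o(1)$. So $\eta<-h^{3/4}$ in the first case and $\eta>h^{3/4}$ in the second.

At a point of $\mathcal M$ with $|\eta|\le h^{3/4}$, we compare the regular solution with the solution of Proposition \ref{prop:outer} that has the same $\sigma$ and $\eta$. Let $\delta G$ and $\delta v$ be the differences of their values at $r_0$, regular minus outer. By Lemma \ref{lem:sign}, $\pm\delta G>0$ when $\eta=\pm h^{3/4}$. Therefore
\[
\mathcal D\cup\{\eta<-h^{3/4}\}\cup\{\delta G<0\}\qquad\text{and}\qquad\mathcal U\cup\{\eta>h^{3/4}\}\cup\{\delta G>0\}
\]
are disjoint open subsets of the rectangle.

If two disjoint open subsets of a closed rectangle contain its bottom and top edges respectively, then their complement contains a connected set joining the other two edges (see \cite{MS}). On this connected set $\delta G=0$, and
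\[
\delta v=v_\ii(r_0)-v_\oo(r_0)+o(1).
\]
By Proposition \ref{prop:euler}(c), $\delta v$ vanishes at some point of it. There the two solutions have the same $v$, $G$ and $\xi$ at $r_0$, hence the same $a$ and $w$. The regular solution thus continues to all $r$ as the outer one, and Lemma \ref{lem:symbol} gives \eqref{symbol}.
\end{proof}

\section{Dynamics near the self-similar solution}\label{sec:dyn}

We fix $\sigma$, $\omega$ and $Q$ as in Theorem \ref{thm}(i), and $\Psi$ as in \eqref{Psi}. The notation of Sections \ref{sec:euler} and \ref{sec:match} is no longer in use. We shall show that the linearized flow has only finitely many modes that fail to decay, and then control these by the choice of the data. For focusing NLS, self-similar blow-up is studied by this strategy in \cite{Li}. The potential $W$ is not a small perturbation in norm, and we treat it in the spirit of Keller and Liverani \cite{KL}.

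Let $0<\kappa<1$ and $0\le\tau\le1$. On the time interval $[-1,-\kappa]$ consider the real-linear equation
\begin{equation}\label{weq}
i\partial_tw=H_\tau w+V_1w+V_2\bar w,\qquad V_1=(\sigma+1)|\Psi|^{2\sigma},\quad V_2=\sigma|\Psi|^{2\sigma-2}\Psi^2 .
\end{equation}
By \eqref{symbol}, the $V_j$, their time derivatives and their first two spatial derivatives are bounded by $C_\kappa\langle y\rangle^{-2}$. By Lemma \ref{lem:norms}, \eqref{weq} is well posed in $Y_\tau$, uniformly in $\tau$. For the solution with $w(-1)=w_0$ we put
\[
T_\tau^\kappa w_0=D_\kappa w(-\kappa)\in Y_{\kappa\tau},\qquad|w_0|_{\kappa,\tau}=\sup_{-1\le t\le-\kappa}\|\langle y\rangle^{-2}w(t)\|_{L^2}.
\]
Since $\Psi$ is self-similar, $T^{\kappa\kappa'}_\tau=T^{\kappa'}_{\kappa\tau}T^\kappa_\tau$.

\begin{lemma}\label{lem:LY}
There is $C_0\ge1$, independent of $\kappa$, such that for each $\kappa$ and all sufficiently small $\tau\ge0$,
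\[
\|T_\tau^\kappa w_0\|_{\kappa\tau}\le C_0\kappa^\alpha\|w_0\|_\tau+C_\kappa|w_0|_{\kappa,\tau}.
\]
\end{lemma}

\begin{proof}
Put $\mathsf m=|w_0|_{\kappa,\tau}$, $\mathsf b=\sup_t[w(t)]_\tau$ and $g=V_1w+V_2\bar w$. Then $\|g\|_{L^2}\le C_\kappa\mathsf m$. Integration by parts gives
\[
\|\langle y\rangle^{-2}\nabla w\|_{L^2}\le C(\mathsf m^{1/2}\mathsf b^{1/2}+\mathsf m),\qquad\|[\Delta,\rho_\tau]w\|_{L^2}\le C\tau\mathsf b .
\]
Also $\|\rho_\tau g\|_{L^2}\le C_\kappa\tau(\mathsf m+\mathsf b)$. The equation for $\rho_\tau w$ therefore yields
\begin{equation}\label{weight}
\|\rho_\tau w(t)\|_{L^2}\le[w_0]_\tau+C_\kappa\tau(\mathsf m+\mathsf b).
\end{equation}

The function $Z=H_\tau w$ solves
\[
i\partial_tZ=H_\tau Z+V_1Z+V_2\bar Z+e,\qquad e=-[\Delta,V_1]w-[\Delta,V_2]\bar w,
\]
and $\|e\|_{L^2}\le C_\kappa(\mathsf m^{1/2}\mathsf b^{1/2}+\mathsf m)$. We remove the term $V_2\bar Z$ by a modified energy, as in \cite{PTV}. Up to errors bounded by $C_\kappa(\mathsf b+\mathsf m)(\mathsf m^{1/2}\mathsf b^{1/2}+\mathsf m)$,
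\[
\frac d{dt}\|Z\|_{L^2}^2=\operatorname{Re}\Big(-2i\int V_2\bar Z^2\Big),\qquad\frac d{dt}\int V_2\bar Z\bar w=2i\int V_2\bar Z^2 .
\]
In the second identity we used $\partial_t\bar w=i\bar Z+i\bar g$ and $H_\tau(V_2\bar w)=V_2\bar Z-[\Delta,V_2]\bar w$. The leading terms cancel in $\|Z\|_{L^2}^2+\operatorname{Re}\int V_2\bar Z\bar w$, and the correction is at most $C_\kappa\mathsf b\mathsf m$. Hence, for every $\epsilon>0$,
\[
\|Z(t)\|_{L^2}\le C[w_0]_\tau+\epsilon\mathsf b+C_{\kappa,\epsilon}\mathsf m .
\]
Together with \eqref{weight} and $|W_\tau|\le C\rho_\tau$, this gives $\mathsf b\le C[w_0]_\tau+C_\kappa\mathsf m$ for small $\tau$.

Finally, $i\partial_tw=Z+g$ implies $\|w(t)-w_0\|_{H^2}\le C\mathsf b+C_\kappa\mathsf m$. So $\|w(t)\|_\tau\le C_0\|w_0\|_\tau+C_\kappa\mathsf m$, and we conclude by Lemma \ref{lem:norms}.
\end{proof}

\begin{lemma}\label{lem:weak}
Fix $\kappa$. Let $\tau\to0$ along a sequence, and let $w_0$ depend on $\tau$ with $\|w_0\|_\tau\le1$. Let $d$ be the difference of the solutions of \eqref{weq} with datum $w_0$ for the operators $H_\tau$ and $H_0$. Then $\sup_t\|\langle y\rangle^{-2}d(t)\|_{L^2}\to0$, and $d(-\kappa)\to0$ weakly in $Y_0$.
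\end{lemma}

\begin{proof}
The function $d$ solves \eqref{weq} for $H_0$, with zero datum and the source $W_\tau w$. The source is bounded in $L^2$ and tends to zero locally uniformly. Also $d$ is bounded in $Y_0$, so $\partial_td$ is bounded in $L^2$ and $d$ is bounded in $H^2$. Any weak limit solves the homogeneous equation with zero datum, and vanishes by the $L^2$ estimate. Both assertions follow from the theorems of Rellich and Arzel\`a--Ascoli and the embedding $H^2\subset Y_0$.
\end{proof}

\begin{lemma}\label{lem:split}
There are $0<\kappa<\vartheta<1$ and a bounded real-linear projection $\Pi$ on $Y_0$, of finite rank and commuting with $T=T_0^\kappa$, with the following properties. On the range of $\Pi$, $T$ is invertible and $\|T^{-1}\|\le\frac1{2\vartheta}$. Moreover, as $\tau\to0$,
\begin{align}
\|T_\tau^\kappa w\|_{\kappa\tau}&\le\tfrac\vartheta4\|w\|_\tau+C\|\Pi w\|_0,\label{stable}\\
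\|\Pi T_\tau^\kappa w-T\Pi w\|_0&\le o(1)\|w\|_\tau .\label{unstable}
\end{align}
\end{lemma}

\begin{proof}
Choose $\kappa_1$ with $C_0\kappa_1^\alpha\le\frac1{100}$, and let $S=T_0^{\kappa_1}$. Bounded subsets of $Y_0$ are precompact for the seminorm $|\cdot|_{\kappa_1,0}$, by the theorems of Rellich and Arzel\`a--Ascoli. So by Lemma \ref{lem:LY}, $S$ reduces the Kuratowski measure of noncompactness by a factor $\frac1{100}$. By Nussbaum's theorem \cite{Nu}, the spectrum of its complexification in $\{|z|>\frac1{100}\}$ then consists of isolated eigenvalues of finite multiplicity.

Choose $\frac1{10}<\theta_0<\theta<\theta_1<1$ such that there is no spectrum with $\theta_0\le|z|\le\theta_1$. Let $\Pi$ be the spectral projection for $|z|>\theta$, which is real and has finite rank. Then $\|S^j(1-\Pi)\|\le C\theta_0^j$, and $\|S^{-j}\|\le C\theta_1^{-j}$ on the range of $\Pi$.

Put $\kappa=\kappa_1^j$. We apply Lemma \ref{lem:LY} $j$ times, and replace the resulting seminorms by their values for $\tau=0$, using Lemma \ref{lem:weak}. This gives
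\begin{align*}
\|T_\tau^\kappa w\|_{\kappa\tau}&\le100^{-j}\|w\|_\tau+C\sum_{k<j}100^{k-j}\|S^kw\|_0+o(1)\|w\|_\tau\\
&\le\big(C\theta_0^j+o(1)\big)\|w\|_\tau+C_j\|\Pi w\|_0,
\end{align*}
where $C$ does not depend on $j$. We take $j$ large and $\vartheta=\theta^j$. This gives \eqref{stable} and the bound on $T^{-1}$. Since $\Pi$ has finite rank, \eqref{unstable} follows from Lemma \ref{lem:weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}{\rm(ii)}]
Let $\chi\in C_c^\infty(\R^3;[0,1])$ be equal to one near the origin. We have $|\Psi|\le C|\bx|^{-1/\sigma}$ and $|\nabla\Psi|\le C|\bx|^{-1-1/\sigma}$ uniformly in $t$, and $\sigma>2$. So by shrinking $\chi$ we can make $\chi\Psi(t)$ as small as we wish in $H^1\cap L^{2\sigma+2}$, uniformly in $t<0$. We fix such a $\chi$, and take $\kappa$, $\vartheta$ and $\Pi$ from Lemma \ref{lem:split}.

\emph{Step 1: the nonlinear step.} Put $\chi_\tau(y)=\chi(\sqrt\tau\,y)$ and $\Psi_\tau=\chi_\tau\Psi$. Then
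\[
(i\partial_t-H_\tau)\Psi_\tau-f(\Psi_\tau)=[\Delta,\chi_\tau]\Psi-W_\tau\Psi_\tau+(\chi_\tau-\chi_\tau^{2\sigma+1})f(\Psi).
\]
By \eqref{symbol}, the right side is $O(\tau)$ in $Y_\tau$ for $t\in[-1,-\kappa]$. The linearization of $f$ at $\Psi_\tau$ has the coefficients $\chi_\tau^{2\sigma}V_j$. By \eqref{symbol} and Lemma \ref{lem:norms}, these differ from $V_j$ by $O(\tau)$ as multipliers on $Y_\tau$. On the ball of radius $\epsilon$ in $Y_\tau$, the remainder in the linearization has Lipschitz constant $O(\epsilon)$.

Let $\tau$ and $\|w\|_\tau\le\epsilon$ be small. By Duhamel's formula and Gronwall's lemma, the solution $\tilde u$ of $i\partial_t\tilde u=H_\tau\tilde u+f(\tilde u)$ with $\tilde u(-1)=\chi_\tau Q+w$ exists on $[-1,-\kappa]$. It satisfies
\begin{equation}\label{close}
\|\tilde u(t)-\Psi_\tau(t)\|_\tau\le C(\tau+\|w\|_\tau)
\end{equation}
and
\[
D_\kappa\tilde u(-\kappa)=\chi_{\kappa\tau}Q+T_\tau^\kappa w+\mathcal N_\tau(w).
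\]
Here $\|\mathcal N_\tau(0)\|_{\kappa\tau}\le C\tau$, and $\mathcal N_\tau$ has Lipschitz constant at most $C(\tau+\epsilon)$.

Now let $\tau_n=\kappa^n\tau_0$ with $\tau_0$ small. For a solution $u$ of \eqref{ueq}, write $D_{\tau_n}u(-\tau_n)=\chi_{\tau_n}Q+w_n$. As long as the $w_n$ are small,
\begin{equation}\label{iter}
w_{n+1}=T^\kappa_{\tau_n}w_n+g_n,\qquad g_n=\mathcal N_{\tau_n}(w_n).
\end{equation}

\emph{Step 2: the choice of the data.} Since $C_c^\infty$ is dense in $Y_0$, there is a real subspace $\mathcal E\subset C_c^\infty$ that $\Pi$ maps bijectively onto its range. Fix $N\ge1$. We first regard the $g_n$ as given, and consider the recursion in \eqref{iter} for $0\le n<N$ with the conditions
\[
w_0\in\mathcal E,\qquad\Pi w_N=0 .
\]
Put
\[
\mathsf s=\max_n\vartheta^{-n}\|w_n\|_{\tau_n},\qquad\mathsf p=\max_n\vartheta^{-n}\|\Pi w_n\|_0,\qquad\mathsf g=\max_n\vartheta^{-n}\|g_n\|_{\tau_{n+1}}.
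\]
Solving for $\Pi w_n$ in terms of $\Pi w_{n+1}$ and using \eqref{unstable}, we get $\mathsf p\le\frac12\mathsf p+C\mathsf g+o(1)\mathsf s$ as $\tau_0\to0$. From \eqref{stable} and $\|w_0\|_{\tau_0}\le C\|\Pi w_0\|_0$ we get $\mathsf s\le\frac14\mathsf s+C\mathsf p+C\mathsf g$. Hence $\mathsf s\le C\mathsf g$ for small $\tau_0$, uniformly in $N$.

For $\mathsf g=0$, this shows that $w_0\mapsto\Pi w_N$ is injective on $\mathcal E$. It is a linear map between spaces of the same finite dimension, so the linear problem always has a unique solution. Since $\kappa<\vartheta$, the contraction principle now gives a solution of the nonlinear problem \eqref{iter} with $\mathsf s\le C\tau_0$.

As $N\to\infty$, a subsequence of the initial values converges in $\mathcal E$. By continuity, the orbit of the limit $w_0$ satisfies
\[
\|w_n\|_{\tau_n}\le C\tau_0\vartheta^n\quad\text{for all }n\ge0 .
\]

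\emph{Step 3: conclusion.} The solution of \eqref{ueq} with
\[
u(-\tau_0)=\chi\Psi(-\tau_0)+D_{\tau_0}^{-1}w_0\in C_c^\infty(\R^3)
\]
thus exists in $\Sigma^2$ on $[-\tau_0,0)$. The second term tends to zero in $H^1\cap L^{2\sigma+2}$ as $\tau_0\to0$. By \eqref{close}, and since $Q$ vanishes at infinity, $D_{|t|}u(t)\to Q$ uniformly as $t\uparrow0$. We define $\psi$ by \eqref{frame} with $T=2\tau_0$. Since $Q$ is radial, the rotation does not affect the limit, and $\psi$ has all the asserted properties.
\end{proof}

\end{document}
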